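\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\afr}{\alpha_{\mathsf{fr}}}
\newcommand{\asat}{\alpha_{\mathsf{sat}}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ent}{\mathsf{h}}

\title{The freezing transition of random constraint satisfaction problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The freezing transition of a random constraint satisfaction problem is the density above which \emph{every} cluster of solutions, and not just a typical one, has a linear number of frozen variables. We locate it for large $k$ in three models. For random $k$-\textsc{sat} it occurs at
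\[
2^{k-1}\Big(\log 2+\frac{3\log^2k-2\log k\log\log k+O(\log k)}{2k}\Big),
\]
and for random $k$-\textsc{nae-sat} at half of this value. In both cases the leading term is half of the satisfiability threshold, as statistical physics predicts. The earlier rigorous bounds differed by a factor of order $k/\log k$. For $k$-colorings of $G(n,d/n)$ the transition occurs at $d=2k\log k-3\log k+O(\log\log k)$. Consequently, for a set of $d$ of density one, every optimal coloring has almost all of its vertices frozen. For colorings the proof counts clusters in place of solutions and computes the cost of their free trees.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Statistical physics describes the solution space of a random constraint satisfaction problem through a sequence of phase transitions \cite{kmrsz07,zk07}. As constraints are added, the solutions split into clusters, typical clusters acquire frozen variables, the mass condenses on a few clusters, and finally the solutions disappear. This paper concerns one more transition in the sequence, the point at which the \emph{last} cluster without frozen variables disappears. It is called the \emph{freezing} transition. It has attracted attention because the solutions found by known heuristics are observed to be unfrozen \cite{mmw07,zk07,bdsz16}.

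We first consider formulas. Let $F$ consist of $m=\lfloor\alpha n\rfloor$ independent clauses on $n$ Boolean variables. Each clause has $k$ distinct uniformly chosen variables with independent uniform signs. In $k$-\textsc{sat} a clause is violated if all its literals are false, and in $k$-\textsc{nae-sat} it is violated if they are all equal. Let $\iota$ be the number of violating patterns, so that $\iota=1$ and $\iota=2$ respectively. The satisfiability threshold is $\asat=(1+o_k(1))2^k\log2/\iota$ \cite{am06,ap04,dss22}.

Two solutions are adjacent if they differ in one variable, and \emph{clusters} are the connected components of the resulting graph. A variable is \emph{frozen} in a cluster if it is constant on that cluster. Each cluster has a \emph{core}, a set of frozen variables that is found by the coarsening algorithm of Section~\ref{sec:model}. The following was known.
\begin{itemize}
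\item Typical solutions acquire frozen variables at densities of order $2^k\log k/k$ \cite{ac08,mr13}. This is the \emph{rigidity} transition, and it bounds the freezing transition from below.
\item Achlioptas and Ricci-Tersenghi \cite{ar09} proved that in $k$-\textsc{sat} every cluster has frozen variables once $\alpha\ge(4/5+o_k(1))\asat$.
\end{itemize}
Braunstein, Dall'Asta, Semerjian and Zdeborov\'a \cite{bdsz16} studied the problem by the non-rigorous cavity method, for bicolorings of regular hypergraphs. They predicted that for large $k$ freezing occurs at half of the satisfiability threshold. Our first theorem proves this for both models above and gives two further terms. Put
\begin{equation}\label{eq:afr}
\Gamma_k:=\frac{3\log^2k-2\log k\log\log k}{2k},\qquad \afr:=\frac{2^{k-1}}{\iota}\big(\log2+\Gamma_k\big).
\end{equation}

\begin{thm}\label{thm:sat}
There are absolute constants $k_0$ and $C$ such that for $k\ge k_0$ the following hold with high probability, in random $k$-\textsc{sat} and in random $k$-\textsc{nae-sat}.
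\begin{enumerate}
\item[(a)] If $\alpha\le\afr-C2^k\log k/k$, then some cluster has an empty core and at most $\log n$ frozen variables.
\item[(b)] If $\alpha\ge\afr+C2^k\log k/k$, then the core of every cluster contains at least $(1-\log k/k)n$ variables.
\end{enumerate}
\end{thm}

Between freezing and unsatisfiability we determine how far a cluster can be from completely frozen. Let $\mathsf{free}(F)$ be the maximum, over all clusters, of the number of variables that are not frozen.

\begin{thm}\label{thm:free}
Fix $\gamma\in(1/2,1)$ and $\eps>0$. If $k\ge k_0(\gamma,\eps)$ and $\alpha=\gamma2^k\log2/\iota$, then with high probability $F$ is satisfiable and
\[
\Big|\frac kn\,\mathsf{free}(F)-\log\frac{\gamma}{2\gamma-1}\Big|\le\eps .
\]
\end{thm}

\begin{remark}
In Theorem~\ref{thm:sat}(a), the only variables that may be frozen are those close to a short cycle of the factor graph. Our theorems confine the transition to a narrow window. We do not prove that there is a single critical point inside the window, and we do not treat small $k$.
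\end{remark}

\subsection{Freezing of colorings}
Clusters, frozen vertices and cores are defined in the same way for the proper $k$-colorings of a graph, where a move recolors one vertex. For $G(n,d/n)$, Molloy \cite{m18} determined the rigidity transition, which lies at $d=(1+o_k(1))k\log k$. Coja-Oghlan \cite{c13} showed that all colorings are frozen when $d\ge2k\log k-\log k-O(1)$, that is, within a constant of the colorability threshold. He raised the problem of finding the degree at which this begins. (His notion of frozen also allows moves that change a small linear number of vertices.) We find this degree, for single-vertex moves, up to $O(\log\log k)$.

\begin{thm}\label{thm:col}
There are absolute constants $k_0$ and $C$ such that for $k\ge k_0$ the following hold with high probability in $G(n,d/n)$.
\begin{enumerate}
\item[(a)] If $d\le2k\log k-3\log k-4$, then some cluster of $k$-colorings has no frozen vertex.
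\item[(b)] If $d\ge2k\log k-3\log k+C\log\log k$, then the core of every $k$-coloring contains at least $(1-2\log\log k/\log k)n$ vertices.
\end{enumerate}
\end{thm}

Part (a) only uses the fact that a $(k-1)$-coloring leaves one color available to every vertex. The substance is part (b), which says that this trivial source of unfrozen clusters is essentially the last to survive.

\begin{cor}\label{cor:opt}
There is a set $S\subset(0,\infty)$ of asymptotic density one with the following property. For $d\in S$, with high probability every coloring of $G=G(n,d/n)$ with $\chi(G)$ colors has at least $(1-o_d(1))n$ frozen vertices.
\end{cor}

\subsection{Related works}
The coarsening algorithm, also called whitening, was introduced in connection with survey propagation \cite{p02,mmw07}. Its typical behavior is analyzed in \cite{m18,mr13}. Its large deviations are the subject of \cite{ar09} and \cite{bdsz16}, which are the works closest to Theorems~\ref{thm:sat} and~\ref{thm:free}. In particular, the device of labeling each variable by the time at which it is freed comes from \cite{bdsz16}. Freezing in small instances of $3$-\textsc{sat} was studied numerically in \cite{az08}.

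Bresler and Huang \cite{bh21} proved that low-degree polynomial algorithms fail for random $k$-\textsc{sat} above a constant multiple of $2^k\log k/k$. Theorem~\ref{thm:sat} therefore shows that unfrozen clusters persist far beyond the reach of these algorithms.

Our treatment of colorings shares the idea of counting clusters with the approach of Nam, Sly and Sohn \cite{nss} to the condensation regime of regular \textsc{nae-sat}, which builds on \cite{ssz22}. They count clusters, describe a cluster by its frozen part and a collection of free trees, and compute the first moment by assigning a separate cost to each tree once the boundary data are fixed. We count clusters that are exponentially rare, and similarly assign costs to the trees along which coarsening spreads. At our precision their local limit theorem and resampling argument are not needed. Counting clusters through locally extremal representatives goes back to \cite{kkks98,am99}. The weights in our second moment computation extend those of Achlioptas and Peres \cite{ap04}.

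\subsection{Heuristic description of freezing}\label{subsec:heur}
Nothing in this subsection is used in the proofs.

A solution has an empty core exactly when the variables can be ordered so that the solution still satisfies each clause after the earliest literal of that clause is deleted. For a fixed order this is a formula with clauses of length $k-1$, which explains the factor $1/2$.

The term $\Gamma_k$ is the entropy gained by choosing the order. A variable of rank $xn$ is the earliest in a fraction about $e^{-kx}$ of its clauses. Its relative rank can therefore move by about $e^{kx}/k^2$ before a constraint notices, so that specifying it is worth $2\log k-kx$ in entropy. This remains true until $kx\approx\log k-\log\log k$, after which coarsening proceeds unaided. Integrating over $x$ gives $\Gamma_k$.

For colorings, a count of solutions gives the wrong answer. Measure entropy in units of $n\log k/k$. At $d=2k\log k-3\log k$ the expected number of $k$-colorings has entropy $1$. Shrinking one color class to size $an/k$ costs $(1-a)^2$. Giving each vertex of that class a second available color costs a further $a$, and then the core is empty. At $a=1/2$ the total is only $3/4$. So the expected number of unfrozen colorings stays exponentially large up to $d\approx2k\log k-\frac52\log k$. However, each of these colorings lies in the cluster of a $(k-1)$-coloring. The expectation is large only because very rare clusters are very big.

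\subsection{Proof ideas}
\subsubsection{Counting clusters}
We count only colorings in which no vertex can move to a larger class. Every cluster contains one. In such a coloring, a vertex of a small class can escape to an ordinary color only after some of its neighbors have been freed. These neighbors may need help in turn, and this produces a tree. We record the history of the few classes that lose a substantial share of their vertices, and we sum over the trees by a generating function. The cost $a$ in Section~\ref{subsec:heur} then becomes $2a$, and $(1-a)^2+2a\ge1$. A potential function shows that cooperation among several classes cannot reduce the total.

\subsubsection{Moment computations for formulas}
The upper bounds follow from a first moment over solutions and coarsely specified orders. For the lower bounds we apply the second moment method to a weighted count of solutions with labels. The weights are chosen to have no Fourier coefficients of degrees one and two. As a result the normalized second moment tends to $1$, and no sharp threshold theorem is needed. The term $\Gamma_k$ reappears in the contribution of pairs of nearly identical solutions.

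\subsection{Organization of the article}
Section~\ref{sec:model} defines cores, labeled solutions and reduced colorings. Section~\ref{sec:first} proves the upper bounds for formulas, and Section~\ref{sec:second} completes the proofs of Theorems~\ref{thm:sat} and~\ref{thm:free}. Section~\ref{sec:col} proves Theorem~\ref{thm:col} and Corollary~\ref{cor:opt}.

\subsection{Notational conventions}
We take $k$ large and then $n$ large in terms of $k$. An event holds \emph{with high probability} (whp) if its probability tends to $1$ as $n\to\infty$. The symbol $o(\cdot)$ refers to this limit, and $o_k(1)$ denotes a quantity that tends to $0$ as $k\to\infty$. Constants in $O(\cdot)$ are absolute, and $O_k(\cdot)$ allows dependence on $k$. We write $\ent$ for the binary entropy function. For formulas we use the rescaled density
\[
c:=\iota2^{-k}\alpha .
\]

\section{The combinatorial model}\label{sec:model}

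\subsection{Coarsening and cores}
Given a solution $x\in\{\pm1\}^n$ of a formula, a variable \emph{supports} a clause if flipping that variable violates the clause. Since $k\ge3$, a clause has at most one supporter.

\begin{defn}
The \emph{coarsening algorithm} starts from a solution and frees variables one at a time, for as long as possible.
\begin{itemize}
\item In a formula, $v$ may be freed if every clause that it supports contains a variable that is already freed.
\item In a graph with a coloring $\sigma$, a vertex $v$ may be freed if, for some color $\tau(v)\ne\sigma(v)$, all neighbors of $v$ with color $\tau(v)$ are already freed. We call $\tau(v)$ the \emph{escape color} of $v$.
\end{itemize}
The variables that are never freed form the \emph{core}.
\end{defn}

The following facts are standard.

\begin{lemma}\label{lem:core}
The core does not depend on the choices made by the algorithm. All solutions in a cluster have the same core and agree on it. Adding constraints that a solution satisfies can only enlarge its core.
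\end{lemma}

\begin{proof}
For a formula, call a set $A$ of variables closed if each $v\in A$ supports a clause contained in $A$. For a graph, call $A$ closed if each $v\in A$ has neighbors in $A$ of all other colors. No element of a closed set can be the first of that set to be freed, and the final unfreed set is closed. So the core is the largest closed set. This proves the first and the last assertion.

No element of a closed set can be changed on its own. Hence a solution $x'$ adjacent to $x$ agrees with $x$ on the core of $x$, and this core is closed for $x'$ too. The second assertion follows by symmetry.
\end{proof}

\subsection{Labeled solutions}
Set $B:=k^5$ and fix $b\le B$.

\begin{defn}
Let $x$ be a solution and let $t:[n]\to[B]$. The pair $(x,t)$ is \emph{$b$-admissible} if, for every $v$ with $t_v\le b$, each clause supported by $v$ contains a variable with label smaller than $t_v$.
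\end{defn}

Admissibility is preserved when clauses are deleted.

\begin{lemma}\label{lem:flip}
Let $(x,t)$ be $b$-admissible and let $t_v\le b$. Then $v$ is not in the core of $x$. If the ball of radius $2B$ around $v$ in the factor graph is a tree, then $v$ is not frozen in the cluster of $x$.
\end{lemma}

\begin{proof}
The first assertion follows by induction on $t_v$.

For the second, grow a set $T$ from $v$. For each $w\in T$ and each clause supported by $w$, select a variable of that clause with a smaller label and add it to $T$. This stops within $B-1$ generations. Because the ball is a tree, a clause that meets $T$ is of one of two kinds. It may contain exactly one variable of $T$, which does not support it. Otherwise it contains exactly two, namely its supporter and the variable selected from it.

Flip the variables of $T$ in increasing order of their labels. Clauses of the first kind remain satisfied. In a clause of the second kind the selected variable is flipped before the supporter, and in both models the clause is satisfied after each of the two flips. We obtain a path of solutions along which $v$ changes.
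\end{proof}

The expected number of variables whose ball of radius $2B$ is not a tree is $O_k(1)$. So whp there are at most $\log n$ of them.

\subsection{Reduced colorings}
\begin{defn}
A coloring $\sigma$ is \emph{reduced} if every vertex $v$ has a neighbor of each color $j\neq\sigma(v)$ for which $|\sigma^{-1}(j)|\ge|\sigma^{-1}(\sigma(v))|$.
\end{defn}

\begin{lemma}\label{lem:reduced}
Every cluster contains a reduced coloring.
\end{lemma}

\begin{proof}
Choose a coloring in the cluster that maximizes $\sum_j|\sigma^{-1}(j)|^2$. Moving a vertex to a class at least as large as its own would increase this sum.
\end{proof}

\section{The first moment}\label{sec:first}

In this section we bound the number of variables that coarsening can free in a formula. For $1\le i\le k$ put
\[
\xi_i:=1-(i/k)^{1/k},\qquad\text{so that}\qquad \xi_i\le\frac1k\log\frac ki .
\]

\begin{prop}\label{prop:first}
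Let $1\le j<k$, and suppose that
\begin{equation}\label{eq:first}
c\Big(2-\frac{j+\log k}{k}\Big)>\log2+\sum_{i=j}^{k-1}\frac{\log(ki)}{ki}+\frac{\log k}k .
\end{equation}
Then whp coarsening frees fewer than $\xi_jn$ variables, whichever solution it starts from.
\end{prop}

\begin{proof}
Suppose that at least $\xi_jn$ variables are freed, starting from $x$. For $j\le i<k$, let $V_i$ consist of the variables freed at the steps in $(\xi_{i+1}n,\xi_in]$. The set $V_i$ has size $\pi_in+O(1)$, where
\[
\pi_i:=\xi_i-\xi_{i+1}\le\frac1k\log\Big(1+\frac1i\Big)\le\frac1{ki}.
\]
The function $z\log(1/z)$ is increasing on $(0,1/e)$, and $-(1-\xi_j)\log(1-\xi_j)\le\xi_j\le\log k/k$. Hence the number of choices of $x$ and the sets $V_i$ is at most $e^{nH+o(n)}$, where $H$ is the right side of \eqref{eq:first}.

Fix such a choice. No clause is violated by $x$. Moreover, no clause has its supporter in $V_i$ and all its other variables outside $V_i\cup\dots\cup V_{k-1}$, since its supporter could not have been freed in time. These are disjoint events for a random clause, with total probability
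\[
\iota2^{-k}\Big(1+\sum_{i=j}^{k-1}k\pi_i(1-\xi_i)^{k-1}\Big)+o(1).
\]
By the mean value theorem,
\[
\frac1k=(1-\xi_{i+1})^k-(1-\xi_i)^k\le k\pi_i(1-\xi_{i+1})^{k-1}.
\]
Therefore $k\pi_i(1-\xi_i)^{k-1}\ge\frac1k\big(1-\frac1{i+1}\big)$, and the total probability is at least $\iota2^{-k}(2-(j+\log k)/k)+o(1)$. The clauses are independent, so a union bound and \eqref{eq:first} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}(b)]
Take $j=\lceil\log k\rceil$. Then
\[
\sum_{i=j}^{k-1}\frac{\log(ki)}{ki}\le\frac{\log k\,(\log k-\log\log k)+\frac12\log^2k+O(\log k)}k=\Gamma_k+O\Big(\frac{\log k}k\Big).
\]
The hypothesis gives $2c\ge\log2+\Gamma_k+2C\log k/k$, so \eqref{eq:first} holds when $C$ is large. Finally, $\xi_j\le\log k/k$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:free}]
Let $y_\star:=\log\frac\gamma{2\gamma-1}$, which solves $\gamma(2-e^{-y_\star})=1$. Take $j=\lfloor ke^{-y_\star-\eps/2}\rfloor$. As $k\to\infty$, the right side of \eqref{eq:first} tends to $\log2$ and the left side tends to a larger limit. Also $\xi_j\le(y_\star+\eps)/k$ for large $k$. The variables of the core are frozen by Lemma~\ref{lem:core}, so the bound follows.
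\end{proof}

\section{The second moment}\label{sec:second}

Fix label counts equal to $n/B+O(1)$, and let $\mathcal T$ be the set of maps $t:[n]\to[B]$ with these counts. The goal of this section is the following.

\begin{prop}\label{prop:second}
In each of the following cases, whp there is a $b$-admissible pair $(x,t)$ with $t\in\mathcal T$.
\begin{enumerate}
\item[(i)] $b=B$ and $2c=\log2+\Gamma_k-C_0\log k/k$, where $C_0$ is a large absolute constant.
\item[(ii)] $b=\lfloor yB/k\rfloor$ and $c=\gamma\log2$, where $\gamma,y>0$ satisfy $\gamma(2-e^{-y})<1$ and $k\ge k_0(\gamma,y)$.
\end{enumerate}
\end{prop}

For the proof we draw $m':=m+\lceil\sqrt n\rceil$ clauses whose $k$ literals are independent and uniform. Whp at least $m$ of them have distinct variables, and the first $m$ such clauses have the law of $F$. In both cases $m'\le2^{k+1}n$.

\subsection{The weighted partition function}
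Let $\bt=(t_1,\dots,t_k)$ be the labels of the variables of a clause, and let $z\in\{\pm1\}^k$ be the values of its literals. Set $\phi_\bt(z):=1$ if $z$ violates the clause, or if flipping $z_i$ would violate it for some $i$ with $t_i=\min\bt\le b$. Otherwise set $\phi_\bt(z):=0$. A pair $(x,t)$ is $b$-admissible for $F$ if $\phi$ vanishes on every clause.

For uniform $z$ we have $\E\phi_\bt\le\iota(k+1)2^{-k}\le3k2^{-k}$. Put $\lambda:=k^32^{-k}$ and $z_S:=\prod_{i\in S}z_i$, and write $\hat w(S):=\E[w(z)z_S]$.

\begin{lemma}\label{lem:weights}
For every $\bt$ there is a function $w_\bt\ge0$ on $\{\pm1\}^k$ that vanishes wherever $\phi_\bt=1$ and satisfies
\[
\hat w_\bt(\emptyset)=1,\qquad\hat w_\bt(S)=0\ \text{ for }|S|\in\{1,2\},\qquad\|w_\bt-(1-\phi_\bt)\|_\infty\le6\lambda .
\]
In particular $|\hat w_\bt(S)|\le9\lambda$ for all $S\ne\emptyset$.
\end{lemma}

\begin{proof}
We look for $w_\bt=(1-\phi_\bt)\sum_{|S|\le2}g_Sz_S$. The conditions on the Fourier coefficients read $(I-M)g=e_\emptyset$, where $M_{S,S'}=\E[\phi_\bt z_Sz_{S'}]$. The matrix $M$ has at most $k^2$ rows, so its operator norm on $\ell^1$ is at most $3\lambda\le1/2$. Hence there is a solution with $\|g-e_\emptyset\|_1\le6\lambda<1$. The last claim follows from $|\hat w_\bt(S)|\le\E|w_\bt-1|$.
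\end{proof}

Let $Z$ be the average, over $x\in\{\pm1\}^n$ and $t\in\mathcal T$, of the product of the weights $w$ of the $m'$ clauses. If $Z>0$ there is a $b$-admissible pair. Since the signs are uniform, $\E Z=1$. Since the clauses are independent,
\begin{equation}\label{eq:Z2}
\E Z^2=\E\big[f^{m'}\big]\le\E\big[e^{m'(f-1)}\big].
\end{equation}
On the right, $x,t,x',t'$ are independent and uniform. The quantity $f=f(x,t,x',t')\ge0$ is the expected product of the two weights that $(x,t)$ and $(x',t')$ give to one random clause. As $\P(Z>0)\ge1/\E Z^2$, it suffices to show that the right side of \eqref{eq:Z2} is at most $1+o(1)$.

We split this expectation according to the overlap
\[
R:=\sum_{s,s'\in[B]}\Big|\frac1n\sum_{v:\,t_v=s,\ t'_v=s'}x_vx'_v\Big|\in[0,1].
\]
Given $t$ and $t'$, the overlap is the maximum of $2^{B^2}$ random variables, each an average of $n$ independent signs. Let $R_0:=1-30\log k/k$. Then
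\begin{equation}\label{eq:Rtail}
\P(R\ge r)\le2^{B^2}e^{-nr^2/2},\qquad\P(R>R_0)\le2^{B^2}e^{-n(\log2-o_k(1))}.
\end{equation}

\subsection{Near-independence regime}
\begin{lemma}\label{lem:indep}
We have $\E[e^{m'(f-1)};R\le R_0]\le1+o(1)$.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_k$ be the variables of the random clause, and let $\bt,\bt'$ be their two label vectors. Averaging over the signs gives
\[
f=1+\sum_{|S|\ge3}\E\Big[\hat w_\bt(S)\,\hat w_{\bt'}(S)\prod_{i\in S}x_{v_i}x'_{v_i}\Big].
\]
Expand each expectation as a sum over the values of $\bt$ and $\bt'$. The $v_i$ are independent, so the term indexed by $S$ is at most $81\lambda^2R^{|S|}$ in absolute value. Thus $f-1\le81\lambda^2k^3R^3(1+R)^k$. For $R\le R_0$ we have $((1+R)/2)^k\le k^{-15}$, and therefore
\[
m'(f-1)\le162\,k^9\Big(\frac{1+R}2\Big)^knR^3\le\frac{nR^3}4 .
\]
By \eqref{eq:Rtail}, $nR^3\to0$ in probability, and $e^{nR^3/4}\le e^{nR^2/4}$ is uniformly integrable.
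\end{proof}

\subsection{Correlated regime}
Write $\phi$ and $\phi'$ for the indicators attached to the random clause by $(x,t)$ and $(x',t')$. Let $\Psi:=\E[\phi\phi']$, where the expectation is over the clause. We have $f-1=\E[(w-1)(w'-1)]$, so Lemma~\ref{lem:weights} gives $f-1\le\Psi+O(\lambda^2)$.

Call the clause \emph{tied} if $\bt$ or $\bt'$ has a repeated entry. This has probability $O(k^2/B)$, so tied clauses contribute $O(k^{-2}2^{-k})$ to $\Psi$. Let $\psi$ be $2^k/\iota$ times the contribution of the untied clauses. Then
\begin{equation}\label{eq:fpsi}
m'(f-1)\le n\big(c\psi+O(k^{-2})\big).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:second}(ii)]
For an untied clause, $\phi=1$ on $2\iota$ patterns if $\min\bt\le b$, and on $\iota$ patterns otherwise. Since $\phi\phi'\le\phi$, we get $\psi\le2-(1-b/B)^k+o(1)=2-e^{-y}+o_k(1)$. So for large $k$ the right side of \eqref{eq:fpsi} is at most $n(\log2-\delta)$, where $\delta=\delta(\gamma,y)>0$. By \eqref{eq:Rtail}, the event $R>R_0$ contributes $o(1)$ to \eqref{eq:Z2}. Lemma~\ref{lem:indep} completes the proof.
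\end{proof}

From now on we are in case (i), so that $c=\frac12\log2+o_k(1)\ge1/3$. For an untied clause, let $I$ and $I'$ be the positions of the smallest entries of $\bt$ and $\bt'$. Then $\phi=1$ exactly when the literals outside position $I$ violate the shortened clause. Given the variables of the clause, the probability over the signs that $\phi=\phi'=1$ is
\begin{equation}\label{eq:pair}
\iota2^{-k}\,\big(1+\mathbf 1\{I=I'\}\big)\,\mathbf 1_{\mathcal A}.
\end{equation}
For \textsc{sat}, $\mathcal A$ is the event that $x_{v_i}x'_{v_i}=1$ for all $i\notin\{I,I'\}$. For \textsc{nae-sat}, it is the event that these products are all equal.

Let $\Delta$ be the fraction of variables on which $x$ and $x'$ differ. For \textsc{nae-sat}, replace $\Delta$ by $\min\{\Delta,1-\Delta\}$.

\begin{lemma}\label{lem:inter}
We have $\E[e^{m'(f-1)};R>R_0,\ \Delta\ge1/k]=o(1)$.
\end{lemma}

\begin{proof}
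Let $X\sim\mathrm{Bin}(k,\Delta)$. By \eqref{eq:pair},
\[
\psi\le\P(X\le1)+\P(X\le2)+o_k(1).
\]
The error term accounts for \textsc{nae-sat} clauses with $X\ge k-2$, in which case $\Delta\le1/2$. Both probabilities decrease in $\Delta$. At $\Delta=1/k$ their sum tends to $4.5/e<1.7$ as $k\to\infty$. Hence \eqref{eq:fpsi} is at most $0.9\,n\log2$, and \eqref{eq:Rtail} applies.
\end{proof}

It remains to treat nearly identical solutions. Put $q(s):=(1-s/B)^{k-1}$.

\begin{lemma}\label{lem:order}
For every $t'\in\mathcal T$ and uniform $t\in\mathcal T$,
\[
\E\exp\Big(-\frac k6\sum_v|q(t_v)-q(t'_v)|\Big)\le\exp\Big(-n\Gamma_k+O\Big(\frac{n\log k}k\Big)\Big).
\]
\end{lemma}

\begin{proof}
Let $\ell:=\log\log k+4$ and $\xi:=(\log k-\ell)/k$. We keep only the terms with $v\in V_0:=\{v:t'_v\le\xi B\}$. Reveal the labels $t_v$, $v\in V_0$, one at a time. At each step every value has conditional probability at most $2/B$.

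Fix $v\in V_0$ and write $q':=q(t'_v)$. Then $q'\ge(1-\xi)^k\ge24\log k/k$. We have $q(s)-q(s+1)\ge(k-1)q(s+1)/B$, so the values $q(s)\ge q'/2$ are spaced at least $kq'/(3B)$ apart. Summing a geometric series over these values and bounding the others directly, we get
\[
\frac2B\sum_{s=1}^Be^{-k|q(s)-q'|/6}\le\frac2B\Big(2+\frac{36B}{k^2q'}\Big)+2e^{-kq'/12}\le\frac{80}{k^2q'} .
\]
The expectation is at most the product of these bounds over $V_0$. We have $|V_0|=n(\xi+O(1/B))$ and $\log(1/q(s))\le(1+2\xi)ks/B$ for $s\le\xi B$. So the logarithm of the product is at most
\[
-n\Big(2\xi\log k-\frac{k\xi^2}2\Big)+O\Big(\frac{n\log k}k\Big).
\]
The expression in parentheses equals $\big(\frac32\log^2k-\ell\log k-\frac12\ell^2\big)/k=\Gamma_k+O(\log k/k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:second}(i)]
By Lemmas~\ref{lem:indep} and~\ref{lem:inter}, it suffices to show that the event $\Delta<1/k$ contributes $o(1)$ to \eqref{eq:Z2}. This event is independent of the labels. Its probability is at most $2\cdot2^{-n}e^{n\ent(1/k)}$, and $\ent(1/k)=O(\log k/k)$.

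By \eqref{eq:pair}, $\psi\le1+\P(\text{untied},\,I=I')$. Given that position $i$ holds the variable $v$, it has the strictly smallest label in both labelings with probability at most $\min\{q(t_v),q(t'_v)\}+o(1)$. Also $\frac kn\sum_vq(t_v)\le1+o(1)$, and the same holds for $t'$. Therefore
\[
\psi\le1+\frac kn\sum_v\min\{q(t_v),q(t'_v)\}+o(1)\le2-\frac k{2n}\sum_v|q(t_v)-q(t'_v)|+o(1).
\]
Insert this in \eqref{eq:fpsi}, use $c\ge1/3$, and apply Lemma~\ref{lem:order}. The contribution is at most
\[
\exp\Big(n\Big(2c-\log2-\Gamma_k+O\Big(\frac{\log k}k\Big)\Big)\Big),
\]
which is $o(1)$ when $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}(a) and of the lower bound in Theorem~\ref{thm:free}]
Admissibility passes to subformulas. So Proposition~\ref{prop:second}(i) gives a $B$-admissible pair at every density covered by Theorem~\ref{thm:sat}(a), provided $C\ge C_0$. Lemma~\ref{lem:flip} and the sentence following its proof give the conclusion.

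For Theorem~\ref{thm:free} we may assume $\eps<y_\star$. Apply Proposition~\ref{prop:second}(ii) with $y=y_\star-\eps/2$. By Lemma~\ref{lem:flip}, whp some cluster has at least $bn/B-O_k(1)-\log n\ge(y_\star-\eps)n/k$ variables that are not frozen.
\end{proof}

\section{Counting clusters of colorings}\label{sec:col}

In this section we set
\[
\eta:=\frac{\log\log k}{\log k},\qquad L:=\lceil\log^2k\rceil,\qquad d:=2k\log k-3\log k+130\log\log k .
\]
Note that $k^\eta=\log k$. Let $G$ be the multigraph on $[n]$ whose $m=\lceil dn/2\rceil$ edges are independent uniform ordered pairs of vertices. Call a coloring \emph{bad} if it is reduced and its core has fewer than $(1-2\eta)n$ vertices.

\begin{prop}\label{prop:bad}
The expected number of bad $k$-colorings of $G$ is $o(1)$.
\end{prop}

\subsection{A priori estimates}
For a map $\sigma:[n]\to[k]$, put $a_j:=k|\sigma^{-1}(j)|/n$ and $D:=\sum_j(a_j-1)^2$. The probability that $\sigma$ is a proper coloring is $(1-1/k-D/k^2)^m$. Using $-\log(1-z)\ge z+z^2/2$, we obtain
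\begin{equation}\label{eq:proper}
k^n\,\P(\sigma\text{ is proper})\le\exp\Big\{\frac{n\log k}k\Big(1-D-65\eta+O\Big(\frac{1+D}k\Big)\Big)\Big\}.
\end{equation}
So the maps with $D>1-20\eta$ contribute $o(1)$ to the expectation in Proposition~\ref{prop:bad}. From now on we fix $\sigma$ with $D\le1-20\eta$. In particular,
\begin{equation}\label{eq:a}
10\eta<a_j\le2\qquad\text{for all }j.
\end{equation}
Call a color $j$ \emph{small} if $a_j\le1-\eta$. There are at most $\eta^{-2}<L$ small colors.

Given that $\sigma$ is proper, the $m$ edges are independent and uniform among the bichromatic pairs. Let $\P_\sigma$ be the law obtained by making the number of edges Poisson with mean $m$. For every event $\mathcal E$,
\begin{equation}\label{eq:poisson}
\P(\mathcal E\mid\sigma\text{ is proper})\le O_k(\sqrt n)\,\P_\sigma(\mathcal E).
\end{equation}
Under $\P_\sigma$, the unordered bichromatic pairs carry independent Poisson numbers of edges with a common mean $p$. Here $\kappa:=pn/k=2\log k+O(\log k/k)$. It follows that
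\begin{equation}\label{eq:kappa}
e^{-\kappa u}\le2k^{-2u}\ \text{ for }0\le u\le2,\qquad\delta:=e^{-\kappa(1-\eta)}\le\frac{2\log^2k}{k^2}.
\end{equation}

\subsection{Histories and free forests}
We describe the coarsening of a bad coloring by two objects. The first records what happens to a few color classes.

\begin{defn}
Let $J$ be a set of at most $L$ colors. Let $U_1,\dots,U_T$ be disjoint subsets of $\sigma^{-1}(J)$, each of size at most $\eta n/k$, where $T\le\log^3k$. Write $U:=U_1\cup\dots\cup U_T$ and
\[
u_j^s:=\frac kn\big|\sigma^{-1}(j)\setminus(U_1\cup\dots\cup U_s)\big|\qquad(j\in J,\ 0\le s\le T).
\]
These data form a \emph{history} if $9\eta\le u_j^T\le1-\eta$ for all $j\in J$, and if either $|J|=L$ or $\min_{j\in J}u_j^T\le10\eta$.
\end{defn}

The second object records the help that the vertices of $U$ receive from the other classes.

\begin{defn}\label{def:forest}
A \emph{free forest} for a history is a rooted forest on $U\cup Y$ whose roots are the vertices of $U$, together with a color $\tau(w)\ne\sigma(w)$ for each $w\in U\cup Y$. We require the following.
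\begin{enumerate}
\item The set $Y$ is disjoint from $\sigma^{-1}(J)$, and $|\sigma^{-1}(j)\setminus Y|\ge(1-\eta)n/k$ for $j\notin J$.
\item If $y$ is a child of $w$, then $\sigma(y)=\tau(w)$ and $\tau(y)\ne\sigma(w)$.
\item Call a root $v$ \emph{borrowing} if $\sigma(v)$ is small, $\tau(v)\notin J$, and $v$ has no child. For each borrowing root, a vertex $y(v)\in Y$ of color $\tau(v)$ is specified.
\end{enumerate}
If the root of $w$ lies in $U_s$, we say that $w$ has \emph{index} $s$, and we put
\[
N(w):=\begin{cases}\sigma^{-1}(\tau(w))\setminus(U_1\cup\dots\cup U_s)&\text{if }\tau(w)\in J,\\ \sigma^{-1}(\tau(w))\setminus Y&\text{if }\tau(w)\notin J.\end{cases}
\]
The forest is \emph{present} in a graph if its edges and the pairs $\{v,y(v)\}$ are edges of the graph, and no $w\in U\cup Y$ has a neighbor in $N(w)$.
\end{defn}

\begin{lemma}\label{lem:witness}
If $\sigma$ is a bad coloring, then some free forest for some history is present.
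\end{lemma}

\begin{proof}
Run the coarsening algorithm. Let $u_j$ be $k/n$ times the current number of unfreed vertices of color $j$, and call $j$ depleted if $u_j\le1-\eta$. Stop as soon as $L$ colors are depleted or some $u_j$ is at most $10\eta$. Neither happens at the start. One of the two must happen eventually, since otherwise the core would have at least $(k-L)(1-\eta)n/k\ge(1-2\eta)n$ vertices.

Let $J$ be the set of depleted colors at this moment, and let $U$ be the set of freed vertices with colors in $J$. Cut $U$, in the order of freeing, into consecutive blocks $U_s$ of size $\lfloor\eta n/k\rfloor$, the last of which may be smaller. By \eqref{eq:a} there are at most $3L/\eta\le\log^3k$ blocks. This is a history.

Let $\tau$ be the escape color. Let $Y$ be the smallest set such that, whenever $w\in U\cup Y$ and $\tau(w)\notin J$, all neighbors of $w$ with color $\tau(w)$ belong to $Y$. Each $y\in Y$ is such a neighbor of at least one $w$, and we choose one of these as its parent. A child is freed before its parent, so this defines a forest with roots in $U$.

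Condition (1) holds because all vertices of $Y$ have been freed and the colors outside $J$ are not depleted. When a child $y$ of $w$ is freed, $w$ is an unfreed neighbor of $y$. Hence $\tau(y)\ne\sigma(w)$, which gives (2). If $v$ is borrowing, then $a_{\sigma(v)}\le1-\eta<a_{\tau(v)}$. Since $\sigma$ is reduced, $v$ has a neighbor of color $\tau(v)$. This neighbor lies in $Y$, and we take it as $y(v)$.

Finally, $w$ has no neighbor in $N(w)$. If $\tau(w)\notin J$, this holds by the definition of $Y$. If $\tau(w)\in J$, it holds because $w$ is freed no later than its root, and at that time all of $N(w)$ is unfreed.
\end{proof}

\subsection{The cost of the free trees}
Fix a history. For $i\in J$ put $c_i:=2$ if $i$ is small, and $c_i:=1$ otherwise. Define
\[
r_i^s:=\min\Big\{2\min_{j\in J\setminus\{i\}}u_j^s,\ c_i\Big\},
\]
where a minimum over the empty set is $+\infty$.

\begin{lemma}\label{lem:trees}
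The $\P_\sigma$-probability that some free forest for the history is present is at most
\[
\prod_{s=1}^T\prod_{v\in U_s}k^{-r^s_{\sigma(v)}}\log^6k .
\]
\end{lemma}

\begin{proof}
Fix a free forest. The pairs $\{w,w'\}$ with $w'\in N(w)$ are bichromatic, and we claim that no pair is listed twice. Indeed, if $w'\in N(w)$ and $w'\in U\cup Y$, then $\tau(w)\in J$ and $w'$ has a larger index than $w$. The pairs that are required to be edges are also distinct and bichromatic.

By independence, the probability that the forest is present is therefore at most a product of the following factors:
\begin{itemize}
\item $p$ for each edge of the forest and for each borrowing root;
\item $e^{-\kappa u_j^s}$ for each vertex of index $s$ with $\tau(w)=j\in J$;
\item $\delta$ for each vertex with $\tau(w)\notin J$.
\end{itemize}
We sum this product over all free forests.

\smallskip\noindent\emph{Borrowing roots.}
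Fix the set $A$ of borrowing roots and the trees at the other roots. This determines $Y$. The vertex $y(v)$ determines $\tau(v)$, so the number of remaining choices is at most
\[
|Y|^{|A|}\le e^{|Y|}|A|!\le e^{|Y|}|U|^{|A|}.
\]
We account for $e^{|Y|}$ by giving each vertex of $Y$ an extra factor $e$. Each borrowing root then has weight at most $|U|p\delta\le2L\kappa\delta$. We now drop the requirement that the trees be disjoint, so that the sum factorizes over the roots.

\smallskip\noindent\emph{Subtrees.}
Fix an index $s$. Let $z_h$ be the maximum, over vertices $w$, of the total weight of the subtrees of height at most $h$ rooted at $w$. This weight omits the factor $ep$ that attaches $w$ to its parent. A vertex with $\tau(w)\in J$ has no children. Otherwise its children form a subset of a color class, which has size at most $2n/k$. So, with $z_{-1}=0$,
\[
z_h\le\sum_{j\in J}e^{-\kappa u_j^s}+k\delta\exp(2e\kappa z_{h-1}).
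\]
Since $u_j^s\ge9\eta$, the first term is at most $2L\log^{-18}k$. Induction and \eqref{eq:kappa} give $z_h\le\log^{-2}k$ and $\exp(2e\kappa z_h)\le2$ for all $h$.

\smallskip\noindent\emph{Roots.}
Let $v\in U_s$ have color $i$, and put $u':=\min_{j\in J\setminus\{i\}}u_j^s$. The choices with $\tau(v)\in J$ have total weight at most $2Lk^{-2u'}$. If $i$ is not small, the other choices have total weight at most $2k\delta\le4k^{-1}\log^2k$.

Suppose that $i$ is small and $\tau(v)\notin J$. Then $v$ is borrowing or has a child. By condition (2) of Definition~\ref{def:forest}, a child $y$ of $v$ has $\tau(y)\ne i$. So the subtrees at $y$ have total weight at most
\[
z':=\min\big\{2Lk^{-2u'}+2k\delta,\ \log^{-2}k\big\}.
\]
These choices therefore have total weight at most
\[
2L\kappa\delta+k\delta\big(e^{2e\kappa z'}-1\big)\le2L\kappa\delta+4e\kappa k\delta z'\le2Lk^{-2u'}+O\big(k^{-2}\log^5k\big).
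\]
In all cases, the total weight at $v$ is at most $k^{-r_i^s}\log^6k$.
\end{proof}

\subsection{Optimizing over histories}
Define the \emph{cost} of a history by
\[
K:=\sum_{s=1}^T\sum_{i\in J}\big(u_i^{s-1}-u_i^s\big)\big(r_i^s-12\eta\big).
\]
The term $12\eta$ will pay for the factors $\log^6k$ in Lemma~\ref{lem:trees} and for the choice of the history.

\begin{lemma}\label{lem:cost}
Every history satisfies $K+D\ge1-62\eta$.
\end{lemma}

\begin{proof}
For a vector $u=(u_j)_{j\in J}$ with entries at least $9\eta$, write $\bar u_j:=u_j-7\eta$ and $\bar c_j:=c_j-14\eta$. Put
\[
\rho_i(u):=\min\Big\{2\min_{j\ne i}\bar u_j,\ \bar c_i\Big\}\ge4\eta .
\]
Join $u^0=(a_j)_{j\in J}$ to $u^T$ by a path that goes from each $u^{s-1}$ to $u^s$, decreasing one coordinate at a time. During the $s$-th stage we have $u_j\le u_j^s+\eta$ for all $j$, and hence $r_i^s-12\eta\ge\rho_i(u)$. Thus
\begin{equation}\label{eq:path}
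K\ge\sum_{i\in J}\int\rho_i(u)\,|du_i| .
\end{equation}

Suppose first that $|J|=L$. At most $4\eta^{-2}\le L/2$ colors have $a_j\le1-\eta/2$. Each of the other coordinates decreases by at least $\eta/2$. So \eqref{eq:path} gives $K\ge L\eta^2\ge1$.

Suppose next that $\min_ju_j^T\le10\eta$. Consider the potential
\[
P(u):=\min\Big\{\min_i\bar c_i\bar u_i,\ \min_{i\ne j}2\bar u_i\bar u_j\Big\}.
\]
As a function of $u_i$ alone, $P$ is the minimum of $\bar u_i\rho_i(u)$ and a constant, and $\rho_i(u)$ does not depend on $u_i$. So $P$ is $\rho_i(u)$-Lipschitz in $u_i$. By \eqref{eq:path},
\[
K\ge P(u^0)-P(u^T)\ge P(u^0)-6\eta .
\]
It remains to show that $P(u^0)+D\ge1-56\eta$. We check each term of the minimum, using $a_j\le2$.

For a pair $i\ne j$,
\[
2(a_i-7\eta)(a_j-7\eta)+D\ge2a_ia_j+(1-a_i)^2+(1-a_j)^2-56\eta=1+(a_i+a_j-1)^2-56\eta .
\]
For a single color, $\bar c_i(a_i-7\eta)\ge c_ia_i-42\eta$. If $i$ is small, then $c_ia_i+D\ge2a_i+(1-a_i)^2\ge1$. If $i$ is not small, then $c_ia_i\ge1-\eta$.
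\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
Fix $J$ and $T$, for which there are $O_k(1)$ choices. Each of the at most $2Ln/k$ vertices of $\sigma^{-1}(J)$ lies in one of the $T$ blocks or in none. Since $T\log^{-6}k\le1/L$,
\[
\sum_{U_1,\dots,U_T}(\log k)^{-6|U|}\le(1+1/L)^{2Ln/k}\le e^{2n/k}.
\]
The bound of Lemma~\ref{lem:trees} equals $(\log k)^{-6|U|}\exp(-Kn\log k/k)$. By Lemmas~\ref{lem:witness} and~\ref{lem:cost},
\[
\P_\sigma(\sigma\text{ is bad})\le O_k(1)\exp\Big\{\frac{2n}k-\frac{n\log k}k\big(1-62\eta-D\big)\Big\}.
\]
Combine this with \eqref{eq:proper} and \eqref{eq:poisson}, and sum over $\sigma$. The expected number of bad colorings with $D\le1-20\eta$ is at most
\[
O_k(\sqrt n)\exp\Big\{\frac nk\big(-3\log\log k+O(1)\big)\Big\}=o(1).\qedhere
\]
\end{proof}

For the remaining proofs we use the theorem of Coja-Oghlan and Vilenchik \cite{cv16}. It states that there is a sequence $\eps_k\to0$ such that
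\begin{equation}\label{eq:cv}
G(n,d'/n)\text{ is whp $k$-colorable for every fixed }d'\le2k\log k-\log k-2\log2-\eps_k .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:col}]
For (a), note that $(2k-3)\log(k-1)-2\log2>2k\log k-3\log k-3.5$ for large $k$. By \eqref{eq:cv}, the graph whp has a $(k-1)$-coloring. Any single vertex of this coloring can be moved to color $k$, so no vertex is frozen in its cluster.

For (b), Proposition~\ref{prop:bad} and Lemmas~\ref{lem:core} and~\ref{lem:reduced} show that whp every $k$-coloring of $G$ has a core of size at least $(1-2\eta)n$. The multigraph $G$ is simple with probability bounded away from zero as $n\to\infty$. So the same holds for the uniform random graph with $m$ edges. By Lemma~\ref{lem:core}, the property is preserved when edges are added. It therefore holds whp in $G(n,d'/n)$ for every $d'>d$, and we may take $C=131$.
\end{proof}

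\begin{proof}[Proof of Corollary~\ref{cor:opt}]
Let $S$ be the union, over large $k$, of the intervals
\[
\big[\,2k\log k-3\log k+C\log\log k,\ \ 2k\log k-\log k-2\,\big].
\]
The $k$-th interval has length $(2+o_k(1))\log k$, and its distance to the next one is $O(\log\log k)$. So $S$ has density one. For an average degree in the $k$-th interval, the graph is whp $k$-colorable by \eqref{eq:cv}, and Theorem~\ref{thm:col}(b) applies. In particular it has no $(k-1)$-coloring, since that would be a $k$-coloring with an empty core. Thus its chromatic number is $k$, and the claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ac08} D.~Achlioptas and A.~Coja-Oghlan. Algorithmic barriers from phase transitions. In \emph{Proc.\ 49th FOCS} (2008), 793--802.

\bibitem{am99} D.~Achlioptas and M.~Molloy. Almost all graphs with $2.522n$ edges are not 3-colorable. \emph{Electron.\ J.\ Combin.} 6 (1999), R29.

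\bibitem{am06} D.~Achlioptas and C.~Moore. Random $k$-SAT: two moments suffice to cross a sharp threshold. \emph{SIAM J.\ Comput.} 36 (2006), 740--762.

\bibitem{ap04} D.~Achlioptas and Y.~Peres. The threshold for random $k$-SAT is $2^k\log2-O(k)$. \emph{J.\ Amer.\ Math.\ Soc.} 17 (2004), 947--973.

\bibitem{ar09} D.~Achlioptas and F.~Ricci-Tersenghi. Random formulas have frozen variables. \emph{SIAM J.\ Comput.} 39 (2009), 260--280.

\bibitem{az08} J.~Ardelius and L.~Zdeborov\'a. Exhaustive enumeration unveils clustering and freezing in the random 3-satisfiability problem. \emph{Phys.\ Rev.\ E} 78 (2008), 040101.

\bibitem{bdsz16} A.~Braunstein, L.~Dall'Asta, G.~Semerjian and L.~Zdeborov\'a. The large deviations of the whitening process in random constraint satisfaction problems. \emph{J.\ Stat.\ Mech.} (2016), 053401.

\bibitem{bh21} G.~Bresler and B.~Huang. The algorithmic phase transition of random $k$-SAT for low degree polynomials. In \emph{Proc.\ 62nd FOCS} (2021), 298--309.

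\bibitem{c13} A.~Coja-Oghlan. Upper-bounding the $k$-colorability threshold by counting covers. \emph{Electron.\ J.\ Combin.} 20(3) (2013), P32.

\bibitem{cv16} A.~Coja-Oghlan and D.~Vilenchik. Chasing the $k$-colorability threshold. In \emph{Proc.\ 54th FOCS} (2013), 380--389. Full version: arXiv:1304.1063.

\bibitem{dss22} J.~Ding, A.~Sly and N.~Sun. Proof of the satisfiability conjecture for large $k$. \emph{Ann.\ of Math.} 196 (2022), 1--388.

\bibitem{kkks98} L.~Kirousis, E.~Kranakis, D.~Krizanc and Y.~Stamatiou. Approximating the unsatisfiability threshold of random formulas. \emph{Random Structures Algorithms} 12 (1998), 253--269.

\bibitem{kmrsz07} F.~Krzakala, A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian and L.~Zdeborov\'a. Gibbs states and the set of solutions of random constraint satisfaction problems. \emph{Proc.\ Natl.\ Acad.\ Sci.\ USA} 104 (2007), 10318--10323.

\bibitem{mmw07} E.~Maneva, E.~Mossel and M.~Wainwright. A new look at survey propagation and its generalizations. \emph{J.\ ACM} 54 (2007), Art.~17.

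\bibitem{m18} M.~Molloy. The freezing threshold for $k$-colourings of a random graph. \emph{J.\ ACM} 65 (2018), Art.~7.

\bibitem{mr13} M.~Molloy and R.~Restrepo. Frozen variables in random Boolean constraint satisfaction problems. In \emph{Proc.\ 24th SODA} (2013), 1306--1318.

\bibitem{nss} D.~Nam, A.~Sly and Y.~Sohn. One-step replica symmetry breaking of random regular NAE-SAT I. arXiv:2011.14270.

\bibitem{p02} G.~Parisi. On local equilibrium equations for clustering states. arXiv:cs/0212047.

\bibitem{ssz22} A.~Sly, N.~Sun and Y.~Zhang. The number of solutions for random regular NAE-SAT. \emph{Probab.\ Theory Related Fields} 182 (2022), 1--109.

\bibitem{zk07} L.~Zdeborov\'a and F.~Krzakala. Phase transitions in the coloring of random graphs. \emph{Phys.\ Rev.\ E} 76 (2007), 031131.

\end{thebibliography}

\end{document}
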